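# Beating Factor Two for Maximum Weight Matching in One Semi-Streaming Pass

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a deterministic single-pass semi-streaming algorithm for maximum weight matching in general graphs, under adversarial edge order, with approximation ratio $2-\Omega(1/\log^2 n)$. The best previous ratio was $2+\epsilon$, due to Paz and Schwartzman. Our ratio also improves on the greedy algorithm for unweighted bipartite graphs. By a recent lower bound of Assadi, Jiang and Xiang, the advantage over $2$ must tend to zero.

The algorithm builds a fractional matching online. It discards a borderline edge when random walks on the stored edges show that the edge is redundant, and an entropy argument shows that few borderline edges are kept.

## 1. Introduction

The edges of a simple $n$-vertex graph with positive weights $w$ arrive once, in adversarial order. A semi-streaming algorithm uses $O(n\operatorname{polylog} n)$ bits and outputs a matching $M$ at the end. It has ratio $r$ if $\mathrm{OPT}\le r\cdot w(M)$, where $\mathrm{OPT}$ is the maximum weight of a matching.

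### Previous results

Feigenbaum et al. [FKMSZ05] introduced the model. They observed that greedy has ratio $2$ on unweighted graphs, and gave ratio $6$ for weighted graphs. A sequence of improvements led to $4+\epsilon$ [CS14]. Paz and Schwartzman [PS17] then obtained $2+\epsilon$, and Ghaffari and Wajc [GW19] reduced the space of that algorithm. Both use $O(1)$ time per edge. For every choice of $\epsilon$, their guarantees exceed $2$.

Assadi, Jiang and Xiang [AJX26] proved that no single-pass semi-streaming algorithm has a *constant* ratio below $2$, even with randomization and on unweighted bipartite graphs. Their theorem does not exclude a vanishing advantage over $2$. For unweighted graphs, ratio $1+o(1)$ is achievable in barely subquadratic space [ABKL23].

To our knowledge, two questions remained open in semi-streaming space:

1. Is ratio $2$ achievable for weighted graphs?
2. Is ratio $2-1/\operatorname{polylog} n$ achievable, even for unweighted bipartite graphs?

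### New result

We answer both questions positively.

**Theorem 1.** There is a deterministic single-pass algorithm for maximum weight matching in general graphs with ratio
$$2-\Omega(1/\log^2 n).$$
It uses $O(n\log^6 n)$ bits, plus the space needed to handle $O(1)$ input weights. On unweighted graphs it uses $O(n\log^3 n)$ bits. It takes $O(n\operatorname{polylog} n)$ time per edge and polynomial post-processing time.

A randomized implementation takes $\operatorname{polylog} n$ time per edge, uses the same space, and achieves the same ratio with probability at least $1-1/n$.

| Source | Weights | Ratio | Space in bits |
|---|---|---|---|
| Greedy [FKMSZ05] | no | $2$ | $O(n\log n)$ |
| [PS17] | yes | $2+\epsilon$ | $O(\epsilon^{-1}n\log n\log(n/\epsilon))$ |
| [GW19] | yes | $2+\epsilon$ | $O(\epsilon^{-1}\log(1/\epsilon)\,n\log n)$ |
| **This paper** | no | $2-\Omega(1/\log^2 n)$ | $O(n\log^3 n)$ |
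| **This paper** | yes | $2-\Omega(1/\log^2 n)$ | $O(n\log^6 n)$ |

The improvement is in the ratio. We use more space and time per edge than [GW19], and we have not optimized constants.

### Idea and sources

Consider an unweighted graph, and let $\beta=\Theta(1/\log n)$. Each stored edge adds a small amount of *load* to both endpoints. We refuse an edge if an endpoint has load at least $1$, or if the two loads sum to at least $1+\beta$.

A primal-dual analysis of this rule gives essentially ratio $2$, with a gain proportional to $\beta\sum_v\ell_v(1-\ell_v)$, where $\ell_v$ is the load of $v$. This sum is large unless many stored edges are borderline, meaning that they arrive with load sum within $\beta$ of $1$.

The new step limits the number of borderline edges stored. Each vertex carries a probability distribution, and a borderline edge is treated as follows.

* If the two distributions are far apart, we store the edge and mix them. Entropy increases, so this is rare.
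* If they are close, we discard the edge. Suppose many discarded edges form a matching that avoids a vertex cover of the stored graph. We show that the cover must then contain both endpoints of many stored edges. This waste in the cover pays for the discarded edges.

Several ingredients are borrowed. Load-based fractional matching is standard in online algorithms; see, for example, [WW15]. Mixing distributions along edges comes from the cut-matching game [KRV09], and the entropy potential from [KKOV07]. We handle weights by a compressed form of graph unfolding [KLST01, BDL21]. For general graphs we use the folklore principle that small odd sets are harmless when all fractional edge values are small.

## 2. The algorithm

Until Section 5.3, assume that $n\ge2$ and that all weights are **even integers in $[2,W]$**. An unweighted graph is the case $W=2$.

Let $L$ be the least power of two with $L\ge\ln(2nW)$, and set
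$$\beta=\frac{1}{2^{15}L},\qquad \rho=\frac1{8\beta},\qquad \sigma=\frac{\beta^2}{512}.$$
All three are powers of two. We write $t_+=\max(t,0)$.

### 2.1 Cells and links

Let $P=1/\sigma$. Tile $[0,\infty)$ by *basic intervals* as follows. Use unit intervals in $[0,2P]$. For each $i\ge1$, use $P$ intervals of length $2^i$ in $[2^iP,2^{i+1}P]$. The endpoints of basic intervals are *breakpoints*.

Every basic interval is dyadic, that is, of the form $[j2^i,(j+1)2^i]$. Their lengths are nondecreasing from left to right. We also have:

**(R)** If a nonnegative integer $t$ is not a breakpoint, then the neighboring breakpoints $a<t<a'$ are even and satisfy $a'\le(1+\sigma)a$.

Let $\hat w(e)$ be $w(e)$ rounded down to a breakpoint. By (R), $\hat w(e)$ is even and
$$\hat w(e)\le w(e)\le(1+\sigma)\hat w(e).$$

A *cell* is a pair $c=(v,I)$, where $v$ is a vertex and $I\subseteq[0,W]$ is a basic interval. Its *size* is $b_c=|I|$. For a set $C$ of cells, write $b(C)=\sum_{c\in C}b_c$. The number $N$ of cells satisfies
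$$N\le n\cdot\min\{W,\;P(2+\log_2W)\}.$$

Each edge $e=uv$ is split into *links*. Take every pair of basic intervals $I,J\subseteq[0,\hat w(e)]$ for which $I\cap(\hat w(e)-J)$ has positive length $m$. For each such pair, create a link of *length* $m$ between the cells $(u,I)$ and $(v,J)$.

These intersections form the common refinement of two tilings of $[0,\hat w(e)]$. Hence $e$ has at most $2N/n$ links. They have two further properties.

**(L1)** The links of $e$ have total length $\hat w(e)$. Those incident to a given cell $c$ have total length at most $b_c$.

**(L2)** A link between cells $c$ and $d$ has length $\min(b_c,b_d)$.

Property (L1) is immediate. For (L2), note that $\hat w(e)$ is the right endpoint of a longest basic interval in $[0,\hat w(e)]$, so it is a multiple of $|J|$. Thus $\hat w(e)-J$ is dyadic, and two overlapping dyadic intervals are nested.

### 2.2 State

Let $S$ be the set of pairs $(c,s)$, where $c$ is a cell and $s\in\{+1,-1\}$. Then $\ln|S|\le L$. For a distribution $\pi$ on $S$, define its sign flip by $\bar\pi(c,s)=\pi(c,-s)$.

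Each cell $c$ has:

* a *load* $\ell_c$, initially $0$;
* a distribution $\pi_c$ on $S$, initially the point mass at $(c,+1)$.

The distributions are represented implicitly, as explained in Section 5. Define
$$\Delta(c,d)=\tfrac12\|\pi_c-\bar\pi_d\|_1=\Delta(d,c).$$

The algorithm calls a *test* on pairs of cells. The test answers "near" or "far". We call it *valid* if

* the answer "near" implies $\Delta(c,d)\le 1/2$, and
* the answer "far" implies $\Delta(c,d)\ge1/4$.

### 2.3 Processing a link

The stored graph $H$ is initially empty. A link of length $m$ between cells $c$ and $d$, belonging to an edge $e$, is processed as follows.

1. If $\max(\ell_c,\ell_d)\ge1$ or $\ell_c+\ell_d\ge1+\beta$, **block** the link and stop.
2. Call the link *critical* if $\ell_c+\ell_d>1-\beta$ and $\min(\ell_c,\ell_d)\ge1/32$. If it is critical and the test answers "near", **skip** it and stop.
3. Otherwise **accept** the link, with *mass* $x=\sigma m$. Record the link and put $e$ in $H$. Increase $\ell_c$ by $x/b_c$ and $\ell_d$ by $x/b_d$.
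4. If the accepted link was critical, set $\theta_c=\rho x/b_c$ and $\theta_d=\rho x/b_d$, and simultaneously update
$$\pi_c\leftarrow(1-\theta_c)\pi_c+\theta_c\bar\pi_d,\qquad
\pi_d\leftarrow(1-\theta_d)\pi_d+\theta_d\bar\pi_c.$$

At the end, output a maximum $\hat w$-weight matching of $H$.

**Theorem 2.** Suppose every link is processed once, in any order, and all tests are valid. Then the algorithm has ratio at most $2-\beta^2/16$.

We prove this in Sections 3 and 4, using the following immediate facts.

* Loads never decrease. Each increment is at most $\sigma$, so loads never exceed $1+\sigma$.
* Each mixing coefficient satisfies $\theta_c\le\rho\sigma\le1/2$.
* Over any period, $\pi_c$ moves in total variation distance by at most $\rho$ times the increase of $\ell_c$. We call this the *drift bound*.

Let $X$ be the total mass of accepted links. The final loads satisfy
$$\sum_c b_c\ell_c=2X. \tag{1}$$

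## 3. Analysis of the cells

### 3.1 Critical links have little mass

**Lemma 3.** The accepted critical links have total mass at most $X/8$.

*Proof.* Let $\operatorname{Ent}$ denote Shannon entropy with natural logarithms. Let $\mu,\nu$ be distributions at total variation distance $t$, let $0<\theta\le1/2$, and put $\lambda=(1-\theta)\mu+\theta\nu$. Pinsker's inequality, $\mathrm{KL}\ge2\,\mathrm{TV}^2$, gives
$$\begin{aligned}
\operatorname{Ent}(\lambda)-(1-\theta)\operatorname{Ent}(\mu)-\theta\operatorname{Ent}(\nu)
&=(1-\theta)\mathrm{KL}(\mu\|\lambda)+\theta\,\mathrm{KL}(\nu\|\lambda)\\
&\ge 2(1-\theta)\theta^2t^2+2\theta(1-\theta)^2t^2\\
&\ge\theta t^2.
\end{aligned}$$

Consider $\Phi=\sum_c b_c\operatorname{Ent}(\pi_c)$. It starts at $0$ and changes only in Step 4. Sign flips preserve entropy, and $b_c\theta_c=\rho x$. So in Step 4 the term of $c$ changes by at least
$$\rho x\bigl(\operatorname{Ent}(\pi_d)-\operatorname{Ent}(\pi_c)+\Delta(c,d)^2\bigr),$$
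with all quantities evaluated before the update. The symmetric bound holds for $d$. The test answered "far", so $\Phi$ increases by at least
$$2\rho x\,\Delta(c,d)^2\ge\frac{\rho x}{8}=\frac{x}{64\beta}.$$

Every cell has entropy at most $L$. A cell with nonzero entropy belongs to an accepted critical link, so its final load is at least $1/32$. By (1), the final value of $\Phi$ is therefore at most
$$32L\sum_c b_c\ell_c=64LX.$$
The total critical mass is thus at most $64\beta\cdot64LX=X/8$. ∎

### 3.2 Many loads are fractional

Let $q(\ell)=\ell(1-\ell)$ and $Q=\sum_c b_c\,q(\ell_c)$.

**Lemma 4.** At the end, $Q\ge\beta X/2$.

*Proof.* Call an accepted link *low* if $\ell_c+\ell_d\le1-\beta$ just before it is accepted. We first show that the accepted links that are not low have total mass at most $X/4$.

Consider an accepted link that is neither low nor critical. Just before its acceptance, one of its cells has load below $1/32$. The other therefore has load above $\tau=31/32-\beta$. Charge the mass of the link to this second cell.

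The total charge to a cell $c$ is at most $b_c(\ell_c-\tau)_+$, where $\ell_c$ is its final load. Since $\frac{15}{16}(1+\sigma)\le\tau$, we have $(\ell_c-\tau)_+\le\ell_c/16$. By (1), the total charge is at most $X/8$. Adding the bound of Lemma 3 gives $X/4$.

Now track $Q$, which starts at $0$. Accepting a link of mass $x$ at current loads $\ell_c,\ell_d$ changes $Q$ by
$$x(1-2\ell_c)-\frac{x^2}{b_c}+x(1-2\ell_d)-\frac{x^2}{b_d}
\;\ge\;2x(1-\ell_c-\ell_d-\sigma).$$
For a low link this is at least $2x(\beta-\sigma)$. For any other accepted link it is at least $2x(-\beta-\sigma)$, by Step 1. Hence
$$Q\ge2\beta\Bigl(\frac{3X}4-\frac X4\Bigr)-2\sigma X\ge\frac{\beta X}{2}.\qquad∎$$

### 3.3 The links that were not accepted

Fix any set $C$ of cells, and call its members *covered*. A link is *exposed* if neither of its cells is covered. For $j\in\{0,1,2\}$, let $X_j$ be the total mass of accepted links with exactly $j$ covered cells. For a set $F$ of links, let $m(F)$ be its total length.

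**Lemma 5.** Let $F$ be a set of exposed links, none of which was accepted. Suppose that, at each cell $c$, the links of $F$ have total length at most $b_c$. Then
$$m(F)\le\Bigl(1+\sigma-\frac{\beta^2}{8}\Bigr)b(C)+4X_0.$$

*Proof.* Let $F'\subseteq F$ consist of the links whose final loads do not satisfy the blocking condition of Step 1. Loads never decrease, so every link of $F'$ was skipped.

**Part 1: we show that**
$$\beta\,m(F')\le X_0+X_2. \tag{2}$$

Put $g_c=+1$ for $c\in C$ and $g_c=-1$ otherwise. Define the *error* of a cell $c$ by
$$\varepsilon_c=\pi_c\bigl(\{(f,s)\in S: s\,g_f\ne g_c\}\bigr).$$
All errors are initially $0$. Consider an execution of Step 4 on a link of mass $x$ between $c$ and $d$.

* Suppose $g_d=-g_c$. Then $\bar\pi_d$ gives the event $\{s\,g_f\neq g_c\}$ probability exactly $\varepsilon_d$. So $b_c\varepsilon_c$ changes by $\rho x(\varepsilon_d-\varepsilon_c)$, and $b_d\varepsilon_d$ changes by the opposite amount.
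* Suppose $g_d=g_c$. Then each of $b_c\varepsilon_c$ and $b_d\varepsilon_d$ increases by at most $\rho x$.

Consequently, at the end,
$$\sum_c b_c\varepsilon_c\le2\rho(X_0+X_2)=\frac{X_0+X_2}{4\beta}. \tag{3}$$

Now take a link of $F'$ between $c$ and $d$. When it was skipped, we had $\Delta(c,d)\le1/2$ and $\ell_c+\ell_d>1-\beta$. At the end, $\ell_c+\ell_d<1+\beta$. By the drift bound, the final distributions satisfy
$$\Delta(c,d)\le\tfrac12+2\beta\rho=\tfrac34.$$

The link is exposed, so $g_c=g_d=-1$. The event $\{s\,g_f=-1\}$ therefore has probability $1-\varepsilon_c$ under $\pi_c$ and probability $\varepsilon_d$ under $\bar\pi_d$. It follows that $\varepsilon_c+\varepsilon_d\ge1/4$.

Multiply by the length of the link and sum over $F'$. The hypothesis on $F$ gives $m(F')/4\le\sum_c b_c\varepsilon_c$. Together with (3), this proves (2).

**Part 2: we bound $m(F)$.** From now on all loads are final. Define
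$$z_c=\begin{cases}1&\text{if }\ell_c\ge1,\\ \ell_c/(1+\beta)&\text{if }\ell_c<1.\end{cases}$$
Then
$$z_c\le\ell_c-\frac\beta2\,q(\ell_c). \tag{4}$$
For $\ell_c\ge1$ this holds because $q(\ell_c)\le0$. For $\ell_c<1$ it holds because $\ell_c-z_c\ge\beta\ell_c/2$.

Every link of $F\setminus F'$ has $z_c+z_d\ge1$. Every link of $F'$ has
$$z_c+z_d\ge\frac{1-\beta}{1+\beta}\ge1-2\beta.$$
Multiply by link lengths and sum. All links of $F$ are exposed, so by (2),
$$m(F)\le\sum_{c\notin C}b_cz_c+2\beta\,m(F')\le\sum_{c\notin C}b_cz_c+2X_0+2X_2. \tag{5}$$

Counting accepted mass at uncovered and covered cells gives
$$\sum_{c\notin C}b_c\ell_c=2X_0+X_1,\qquad \sum_{c\in C}b_c\ell_c=X_1+2X_2.$$
Substitute (4) and these identities into (5). The terms in $X_2$ cancel, leaving
$$\begin{aligned}
m(F)&\le4X_0+\sum_{c\in C}b_c\ell_c-\frac\beta2\sum_{c\notin C}b_c\,q(\ell_c)\\
&=4X_0+\sum_{c\in C}b_c\Bigl(\ell_c+\frac\beta2q(\ell_c)\Bigr)-\frac\beta2Q.
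\end{aligned}$$

By Lemma 4 and (1), $Q\ge\frac\beta4\sum_{c\in C}b_c\ell_c$. Therefore
$$m(F)\le4X_0+\sum_{c\in C}b_c\,\psi(\ell_c),\qquad\text{where }\;
\psi(\ell)=\Bigl(1-\frac{\beta^2}8\Bigr)\ell+\frac\beta2\ell(1-\ell).$$
The function $\psi$ is increasing on $[0,1+\sigma]$, and $\psi(1+\sigma)\le1+\sigma-\beta^2/8$. This proves the lemma. ∎

## 4. Proof of Theorem 2

We use the integral form of Edmonds' matching duality.

**Theorem (Cunningham and Marsh [CM78]).** In a graph with integer edge weights $a$, the maximum weight of a matching equals the minimum of
$$\sum_v y_v+\sum_B\zeta_B\frac{|B|-1}2$$
over nonnegative integers $y_v,\zeta_B$ such that every edge $uv$ satisfies
$$y_u+y_v+\sum_{B\supseteq\{u,v\}}\zeta_B\ge a(uv).$$
Here $B$ ranges over vertex sets of odd size at least $3$.

Let $D$ be the maximum $\hat w$-weight of a matching in $H$. The output has $w$-weight at least $D$. Apply the theorem to $H$ with weights $\hat w/2$, and double the solution. This gives an optimal dual solution $(y,\zeta)$ for $(H,\hat w)$ whose entries are all even.

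**Choosing the covered cells.** Let $K=1/(8\sigma)$, an integer. Call an odd set $B$ *small* if $|B|\le K$, and *large* otherwise. Write $D=D_0+D_1$, where
$$D_1=\sum_{B\text{ small}}\zeta_B\frac{|B|-1}2.$$

For each vertex $v$, the number
$$y_v+\frac12\sum_{B\ni v,\ B\text{ large}}\zeta_B$$
is an integer. Round it up to a breakpoint $Y_v$. Let $C$ be the set of cells $(v,I)$ with $I\subseteq[0,Y_v]$.

A large set satisfies $|B|\le(1+8\sigma)(|B|-1)$. With (R), this gives
$$b(C)\le\sum_vY_v\le(1+\sigma)(1+8\sigma)D_0. \tag{6}$$

**Exposed links of stored edges.** Let $r(e)$ be the total length of the exposed links of $e=uv$. An exposed link between $(u,I)$ and $(v,J)$ satisfies
$$I\cap(\hat w(e)-J)\subseteq[Y_u,\;\hat w(e)-Y_v].$$
Thus, for $e\in H$, dual feasibility gives
$$r(e)\le(\hat w(e)-Y_u-Y_v)_+\le\sum_{B\supseteq e,\ B\text{ small}}\zeta_B. \tag{7}$$

The graph is simple, so a small set $B$ contains at most $K(|B|-1)/2$ edges. Every accepted link belongs to an edge of $H$. Hence
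$$X_0\le\sigma\sum_{e\in H}r(e)\le\sigma KD_1=\frac{D_1}{8}. \tag{8}$$

**Bounding the optimum.** Let $M^*$ be a maximum $w$-weight matching of the input graph. By (L1), its links have total length $\hat w(M^*)$, and total length at most $b_c$ at each cell $c$. Divide these links into three classes.

1. *Links with a covered cell.* Their total length is at most $b(C)$.
2. *Exposed links of edges in $M^*\cap H$.* An odd set $B$ contains at most $(|B|-1)/2$ edges of $M^*$. By (7), the total length of these links is at most $D_1$.
3. *Exposed links of edges in $M^*\setminus H$.* None of these was accepted. By Lemma 5 and (8), their total length is at most $(1+\sigma-\beta^2/8)\,b(C)+D_1/2$.

Add the three bounds. Using (6) and $\mathrm{OPT}\le(1+\sigma)\hat w(M^*)$, we get
$$\mathrm{OPT}\le(1+\sigma)^2(1+8\sigma)\Bigl(2+\sigma-\frac{\beta^2}8\Bigr)D_0+\frac32(1+\sigma)D_1.$$

We have $(1+\sigma)^2(1+8\sigma)\le1+11\sigma$ and $2+\sigma-\beta^2/8\le2$. So the coefficient of $D_0$ is at most
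$$2+23\sigma-\frac{\beta^2}8\le2-\frac{\beta^2}{16}.$$
The coefficient of $D_1$ is also below $2-\beta^2/16$. Therefore $\mathrm{OPT}\le(2-\beta^2/16)D$. ∎

## 5. Implementation and proof of Theorem 1

A *word* has $O(L)$ bits.

### 5.1 Space, and a deterministic test

By (L2), an accepted link raises the load of one of its cells by exactly $\sigma$, starting from a value below $1$. This can happen at most $1/\sigma$ times per cell. So the number $T$ of accepted links is at most $N/\sigma$.

We store the accepted links in order, each with its edge and a bit saying whether it was critical. We store each load exactly, as the integer $b_c\ell_c/\sigma$. This takes $O(N/\sigma)$ words.

* In general $N=O(nL^3)$, which gives $O(nL^6)$ bits.
* For unweighted graphs $N=2n$, which gives $O(n\log^3n)$ bits.

A maximum weight matching of $H$ can be computed in polynomial time and $O(n+|E(H)|)$ words [Gab90].

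It remains to implement the test without storing the distributions. Let $\Pi$ be the $S\times S$ matrix whose row $(c,+1)$ is $\pi_c$ and whose row $(c,-1)$ is $\bar\pi_c$. Initially $\Pi$ is the identity.

The $i$-th execution of Step 4 multiplies $\Pi$ on the left by a row-stochastic matrix $A_i$. This matrix is determined by the recorded link, and it differs from the identity only in a $4\times4$ principal submatrix. After $t$ executions,
$$\pi_c=\mathbf e_{(c,+1)}A_tA_{t-1}\cdots A_1,$$
where $\mathbf e_{(c,+1)}$ is a unit row vector.

Evaluate this product from left to right, keeping one vector in memory. Each multiplication changes at most four coordinates, which we round to multiples of $2^{-p}$. Multiplying a row vector by a row-stochastic matrix does not increase its $\ell_1$ norm. The total $\ell_1$ error is therefore at most $4T2^{-p}$, which is at most $1/8$ for a suitable $p=O(L)$.

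Computing $\pi_c$ and $\pi_d$ in this way estimates $\Delta(c,d)$ within $1/8$. Answer "near" if the estimate is at most $3/8$, and "far" otherwise. This test is valid, and it uses $O(N+T)$ words and word operations. An edge has $O(L^3)$ links, so the time per edge is $n\cdot\operatorname{poly}(L)$.

### 5.2 A fast randomized test

We use Indyk's $\ell_1$ sketch [Ind06]. Let $\xi^1,\dots,\xi^k$ be vectors with independent standard Cauchy entries. For any fixed vector $a$, the median of the numbers $|\langle\xi^j,a\rangle|$ lies in $(1\pm\frac1{32})\|a\|_1$ with probability $1-e^{-\Omega(k)}$.

Buffer the stream in batches of $n$ edges. A batch has at most $2N$ links, all initially *pending*. We process them in rounds.

**Starting a round.** Draw fresh vectors $\xi^1,\dots,\xi^k\in\mathbb R^S$, where $k$ is a sufficiently large constant times $L$. Compute all the numbers $\langle\xi^j,\pi_c\rangle$ and $\langle\xi^j,\bar\pi_c\rangle$ by replaying the recorded mixing steps in order. This takes $O(k(N+T))$ operations and $O(kN)$ words, within the space bounds above.

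Finite precision suffices. Except with probability inverse polynomial in $nW$, of any prescribed degree, all Cauchy entries have magnitude at most $\operatorname{poly}(nW)$. Such entries can be generated to inverse polynomial accuracy from $O(L)$ random bits each. The replay takes only convex combinations, so rounding errors accumulate at most additively.

For each pending link, we thus obtain an estimate of the value of $\Delta$ at the start of the round, with error at most $1/16$. The distributions and the pending links are fixed before the sketch is drawn. There are $\operatorname{poly}(nW)$ estimates in the whole execution. By a union bound, all of them are accurate with probability at least $1-1/n$.

**Running a round.** Scan the pending links. If the load of either cell of a link has grown by more than $\beta/4$ since the round began, postpone the link to the next round. Otherwise process it, answering a test by "near" exactly when the estimate is at most $3/8$.

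For a processed link, the drift bound shows that $\Delta$ has changed by at most $2\rho\cdot\beta/4=1/16$ since the round began. The total error is at most $1/8$, so the test is valid. Theorem 2 applies because it allows any processing order.

**Time.** Whenever a link is postponed, the sum of its two loads has grown by more than $\beta/4$ in that round. This sum never exceeds $3$. So a batch is finished after at most $12/\beta+1$ rounds, in time $n\cdot\operatorname{poly}(L)$.

Spreading this work over the arrival of the next batch gives $\operatorname{poly}(L)$ time per edge. Any work left when the stream ends is done in post-processing.

### 5.3 Arbitrary weights

We remove the dependence on $W$ by the standard device of ignoring edges far lighter than the heaviest edge.

Let $R$ be the least power of two with $R\ge An^2$, where $A$ is an absolute constant. Take $W=2R^3$, so that $L=O(\log n)$. Let $\delta=\beta^2/16=\Theta(1/\log^2R)$. Since $n/R\le1/\sqrt{AR}$, we can choose $A$ so that $n/R\le\delta/4$ for all $n\ge2$.

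For each integer $j$, define a copy of the algorithm. Copy $j$ receives the edges with $R^j\le w(e)<R^{j+2}$, and gives them the even integer weights
$$2\lfloor w(e)/R^{j-1}\rfloor\in[2R,W].$$

While the largest weight seen lies in $[R^i,R^{i+1})$, we keep only copies $i-1$ and $i$. Copies with larger index have received no edges yet, and copies with smaller index are never needed again. In the randomized version, a copy initializes its arrays while processing its first batch, so starting a copy takes constant time.

At the end, output the matching of copy $i-1$. This copy has received every edge of weight at least $R^{i-1}$. Since $\mathrm{OPT}\ge R^i$, the edges of an optimal matching that it missed weigh at most $\frac n{2R}\mathrm{OPT}$ in total. Rounding loses at most a $1/R$ fraction of each remaining weight.

The total relative loss is thus at most $n/R\le\delta/4$. By Theorem 2, the ratio is at most
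$$\frac{2-\delta}{1-\delta/4}\le2-\frac\delta2=2-\Omega(1/\log^2n).$$
The space and time bounds follow from Sections 5.1 and 5.2 with $L=O(\log n)$. For unweighted graphs, we run the algorithm directly with $W=2$. This completes the proof of Theorem 1. ∎
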